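\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{applemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\bS{{\mathbb S}}
\def\bk{{\Bbbk}}
\def\cG{{\mathcal G}}
\def\cE{{\mathcal E}}
\def\ri{{\mathrm i}}
\def\tr{\operatorname{tr}}
\def\spec{\operatorname{spec}}
\def\ord{\operatorname{ord}}
\def\rank{\operatorname{rank}}
\def\SU{\mathrm{SU}}
\def\SL{\mathrm{SL}}

\begin{document}

\begin{center}
{\Large\bf Orbit closures of the modular group on the compact Ruijsenaars-Schneider phase spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
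The compact forms of the trigonometric Ruijsenaars-Schneider $n$-body system live on moduli spaces of flat $\SU(n)$ connections on the one-holed torus. Their self-duality map is part of an action of $\SL(2,\bZ)$. We determine the orbit closures and the invariant probability measures of this action for every $n$ and every coupling $y$ with $y/\pi$ irrational, in both the type (i) and the type (ii) cases. With finitely many exceptions, every orbit is as large as an explicit finite symmetry group allows. There are only finitely many ergodic measures, and each is either supported on a finite orbit or a Liouville measure. The main step is a classification of the invariant algebraic subvarieties of positive dimension of the complexified phase space. It is obtained from the factorized scattering of the Ruijsenaars-Schneider particles.
\end{abstract}

\section{Introduction}

The many-body systems of Ruijsenaars and Schneider (RS) \cite{RS} possess action-angle maps that exchange positions and actions \cite{R88}. For the compactified trigonometric system of \cite{R95}, Feh\'er and Klim\v c\'\i k \cite{FK} traced this self-duality back to the mapping class group of the one-holed torus. Feh\'er and Kluck \cite{FKl} then showed that the same reduction produces a compact self-dual system at every generic coupling. In their type (i) cases the phase space is $\bC P^{n-1}$, and these systems were quantized in \cite{GH}. In the type (ii) cases the action variables have singularities, which were studied in \cite{FD}.

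This paper concerns a structure shared by all these systems, the action of $\SL(2,\bZ)$. Each Dehn twist moves points along the Liouville tori of an integrable system. We ask which subsets and which measures are preserved by all the twists together.

We first recall the setting. Fix $n\geq 2$ and put $t=e^{2\ri y}$. The phase space of \cite{FKl} is
\begin{equation}
P=\{(A,B)\in \SU(n)\times\SU(n)\mid \rank(AB-tBA)=1\}/\SU(n),
\end{equation}
where $\SU(n)$ acts by conjugation. Equivalently, $ABA^{-1}B^{-1}$ is conjugate to $\mathrm{diag}(t,\dots,t,t^{1-n})$. We assume throughout that
\begin{equation}\label{irr}
t\ \hbox{is not a root of unity}.
\end{equation}
Then $P$ is a compact connected symplectic manifold of dimension $2(n-1)$ \cite{AMM,FKl}. The eigenvalues of $B$ are the particle positions, and $A$ is the Lax matrix. The self-duality map $S$ and the Dehn twist $T$,
\begin{equation}
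S(A,B)=(B^{-1},BAB^{-1}),\qquad T(A,B)=(AB,B),
\end{equation}
generate a symplectic action of $\Gamma:=\SL(2,\bZ)$ on $P$ \cite{FK}.

There is a visible obstruction to the density of orbits. Let $\bZ_k$ denote the group of $k$-th roots of unity. The maps
\begin{equation}\label{sym}
(A,B)\mapsto (g_1A,g_2B),\quad g_1,g_2\in\bZ_n,\qquad \iota\colon (A,B)\mapsto (A^{-1},B^{-1})
\end{equation}
generate an action of the finite group $\cG=(\bZ_n\times\bZ_n)\rtimes\bZ_2$, which is normalized by $\Gamma$. We call a connected component of the fixed set of a subgroup of $\cG$ a \emph{symmetric submanifold} of $P$. There are finitely many of them, they are symplectic, and $\Gamma$ permutes them. Let $P_x$ be the smallest one that contains $x\in P$. Thus $P_x=P$ if $x$ has trivial stabilizer in $\cG$.

Our main result is that, apart from finitely many points, this is the only obstruction. There is a finite set $\cE$ such that
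\begin{equation}\label{main}
\overline{\Gamma x}=\Gamma P_x\qquad\hbox{for every } x\in P\setminus\cE .
\end{equation}
Moreover, every ergodic invariant probability measure is either uniform on a finite orbit or the normalized Liouville measure of some $\Gamma P_x$. Both statements remain true for any subgroup of $\Gamma$ that contains a non-zero power of every Dehn twist. They are deduced from a theorem on the complexification $X$ of $P$, which holds for all $t\in\bC^*$ subject to \eqref{irr}: \emph{an irreducible subvariety of $X$ of positive dimension that is preserved by a non-zero power of every Dehn twist is a component of the fixed set of a subgroup of $\cG$.}

For $n=2$ these statements are known, by work of Previte and Xia \cite{PX}, Cantat and Loray \cite{CL}, and Cantat, Dupont and Martin-Baillon \cite{CDM}. Other classifications for groups of rank one are given in \cite{GT,BM}. For automorphism groups of free groups with more generators, see \cite{CDM2}. For the one-holed torus in higher rank, the results known to us concern ergodicity of the Liouville measure \cite{PiX,GLX}, and so describe almost every orbit only. We know of no earlier classification of orbit closures, invariant measures or invariant subvarieties there for $n\geq3$. A new feature is that invariant subvarieties of intermediate dimension do occur.

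The proof has three steps. First, on an invariant subvariety the eigenvalues of $B$ form strings $b,b/t,b/t^2,\dots$, whose centres move linearly. Second, when the strings are scattered on each other by the RS flows, their phase shifts must respect the linear constraints. The outermost poles of the phase shifts then force the velocities to form a simplex or a cross-polytope. Third, this pattern is shown to come from a subgroup of $\cG$.

Several tools are adapted from earlier work. The string coordinates are a multiplicative version of Wilson's description of Calogero-Moser spaces \cite{W}, and factorized scattering goes back to \cite{R88}. Lemma \ref{trace} is close to results of Oblomkov \cite{Ob} and to the standard generators of the elliptic Hall algebra \cite{BS}. The passage from Dehn twists to Hamiltonian flows follows Goldman and Xia \cite{GX}.

Section 2 collects facts about the complexified phase space. Section 3 contains the classification of the invariant subvarieties (Theorem \ref{alg}) and the finiteness of $\cE$ (Theorem \ref{fin}). The compact systems are treated in Section 4, where Theorems \ref{meas} and \ref{orb} are proved. Section 5 lists open problems, and some auxiliary proofs are given in the appendices.

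\section{Results for the complexified phase space}

In Sections 2 and 3, $t$ is any element of $\bC^*$ that satisfies \eqref{irr}. We fix $\log t$, which defines $t^\kappa$ for $\kappa\in\bQ$. Spectra are counted with multiplicities.

\subsection{Recall of the modular action}

For $\nu\geq1$, let $X_\nu$ be the set of conjugacy classes of pairs of invertible $\nu\times\nu$ complex matrices with
\begin{equation}\label{rk1}
AB-tBA=pq,
\end{equation}
where $p$ is a non-zero column and $q$ is a non-zero row. Every such pair is irreducible. Indeed, otherwise $AB=tBA$ would hold on a non-zero subspace or quotient, and taking determinants would contradict \eqref{irr}.

Let $X\subset X_n$ be defined by $\det A=\det B=1$. The commutator map is a submersion at irreducible pairs, so $X$ is a smooth affine variety. It carries Goldman's holomorphic symplectic form, which is preserved by $\Gamma$ and $\cG$. For a Laurent polynomial $\varphi$, the Hamiltonian flow of $\tr\varphi(B)$ is, up to normalization \cite{Go},
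\begin{equation}\label{flow}
(A,B)\mapsto (Ae^{\tau f(B)},B),\qquad f(B)=\hbox{traceless part of }B\varphi'(B).
\end{equation}

Each primitive vector $v=(v_1,v_2)\in\bZ^2$ determines an oriented simple closed curve. We write $T_v$ for its Dehn twist and $W_v$ for its holonomy. The latter is a word of degree $v_1$ in $A$ and $v_2$ in $B$, defined up to conjugation, and $W_{(0,1)}=B$. As $\Gamma$ is transitive on these vectors, every statement about $B$ has a version for $W_v$.

We call a primitive $v$ \emph{positive} if $v_1,v_2\geq0$. In this case $W_v$ can be written without inverses \cite{OZ}. The torus $(\bC^*)^2$ acts on $X_\nu$ as in \eqref{sym}, and $g$ multiplies $W_v$ by $g^v:=g_1^{v_1}g_2^{v_2}$. The involution $\iota=S^2$ inverts the spectrum of $W_v$. The next lemma is proved in Appendix A.

\begin{lemma}\label{trace}
{\rm (a)} Only finitely many points of $X_\nu$ have given spectra of $A$ and $B$.

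{\rm (b)} A point of $X_\nu$ is determined by the spectra of the $W_v$ with $v$ positive. The functions $\tr W_v^j$, with $v$ positive and $j\geq1$, generate $\bC[X]$.
\end{lemma}

\subsection{String coordinates}

A \emph{string} of length $m$ is a set $\sigma=\{b,b/t,\dots,b/t^{m-1}\}\subset\bC^*$. Its \emph{centre} is $t^{(1-m)/2}b$. Two numbers, or two strings, are \emph{linked} if they lie in the same coset of $t^{\bZ}$.

Suppose that $(A,B)$ satisfies \eqref{rk1} on $V=\bC^\nu$ and that $B$ is diagonalizable. Let $E_b$ be its spectral projectors, with $E_b=0$ if $b$ is not an eigenvalue. Since $(b-tb')E_{b'}AE_b=E_{b'}pqE_b$, we have
\begin{equation}\label{AJ}
E_{b/t}\,pq\,E_b=0,\qquad
A=J+\sum_{b\neq tb'}\frac{E_{b'}pqE_b}{b-tb'},\qquad J:=\sum_bE_{b/t}AE_b .
\end{equation}
The \emph{string coordinate} of the above $\sigma$ is $c_\sigma:=qJ^{m-1}E_bp$. We call $\sigma$ \emph{active} if $c_\sigma\neq0$.

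\begin{lemma}\label{str}
{\rm (a)} The numbers $c_\sigma$ determine the point of $X_\nu$, among those with diagonalizable $B$.

{\rm (b)} Replacing $A$ by $Ah(B)$, with $h(B)$ invertible, multiplies $c_\sigma$ by $\prod_{b\in\sigma}h(b)$.

{\rm (c)} If any two linked active strings have the same centre, then $\spec B$ is the union of the active strings.
\end{lemma}

\begin{proof}
By \eqref{AJ}, the span of the vectors $J^jE_bp$ is invariant under $A$ and $B$. Hence it equals $V$. Likewise the rows $qE_bJ^j$ span $V^*$. The pairing of such a row with such a vector is a string coordinate or zero. Thus the $c_\sigma$ determine $(V,E_b,J,p,q)$ up to isomorphism, and \eqref{AJ} recovers $A$. This proves (a).

In (b), $J$ and $q$ are replaced by $Jh(B)$ and $qh(B)$, which gives the claim.

By the pairing above, the multiplicity of an eigenvalue $b$ is the rank of the matrix $(c_\sigma)_{\sigma\ni b}$, whose rows and columns are labelled by the two ends of $\sigma$. Under the assumption of (c), each row and each column has at most one non-zero entry.
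\end{proof}

\subsection{Factorized scattering}

\begin{lemma}\label{schur}
Let $B$ be diagonalizable and let $V=V_1\oplus V_2$ be a $B$-invariant decomposition with $V_2\neq0$. Suppose that no eigenvalue of $B_1=B|_{V_1}$ is linked to one of $B_2=B|_{V_2}$. Then the blocks $A_{11}$ and $A_{22}$ are invertible. With $\Delta:=A_{22}-A_{21}A_{11}^{-1}A_{12}$, the pairs $(\Delta,B_2)$ and $(A_{22}h(B_2),B_2)$ define the same point of $X_{\dim V_2}$, where
\begin{equation}
h(b)=\frac{\chi(b)^2}{\chi(tb)\chi(b/t)},\qquad \chi(b):=\det(b-B_1).
\end{equation}
The string coordinates of $(A_{22},B_2)$ are those of $(A,B)$ for the strings in $\spec B_2$.
\end{lemma}

\begin{proof}
We have $A_{ij}B_j-tB_iA_{ij}=p_iq_j$, and $J$ is block diagonal. This gives the last assertion.

By the proof of Lemma \ref{str}, a subspace of $V_1$ invariant under $A_{11}$ and $B_1$ equals $V_1$ if it contains $p_1$, and is zero if $q_1$ annihilates it. If $q_1$ annihilates $\ker A_{11}$, then this kernel is invariant. If not, then the image of $A_{11}$ contains $p_1$ and is invariant. So $A_{11}$ is invertible, and the same holds for $A_{22}$.

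Direct multiplication gives $\Delta B_2-tB_2\Delta=p'q'$, where
\[
p'=p_2-A_{21}A_{11}^{-1}p_1,\qquad q'=q_2-q_1A_{11}^{-1}A_{12}.
\]
For $b\in\spec B_2$ we have
\[
E_bA_{21}=E_bp_2q_1(B_1-tb)^{-1},\qquad A_{12}E_b=(b-tB_1)^{-1}p_1q_2E_b .
\]
Put $n_1=\dim V_1$. The identity $1-q_1M^{-1}p_1=\det(M-p_1q_1)/\det M$, applied to $M=A_{11}(B_1-tb)$ and to $M=(b-tB_1)A_{11}$, yields
\[
E_bp'=t^{n_1}\frac{\chi(b)}{\chi(tb)}E_bp_2,\qquad q'E_b=t^{-n_1}\frac{\chi(b)}{\chi(b/t)}q_2E_b .
\]
The block $E_{b/t}A_{21}A_{11}^{-1}A_{12}E_b$ is a multiple of $E_{b/t}p_2q_2E_b=0$. Hence $\Delta$ and $A_{22}$ have the same operator $J$. For a string from $b$ to $b'=b/t^{m-1}$, the coordinate is therefore multiplied by $\chi(b)\chi(b')/(\chi(tb)\chi(b'/t))$. This is the telescoped product of $h$ over the string, and Lemma \ref{str} finishes the proof.
\end{proof}

Now let $V=\bigoplus_uV_u$ be a $B$-invariant decomposition with mutually unlinked spectra, labelled by a totally ordered set. Apply Lemma \ref{schur} to the compression of $(A,B)$ to $V_{>u}\oplus V_u$, with $V_2=V_u$. We denote the resulting point by $x_u^+=(\Delta_u^+,B_u)$. The opposite order gives $x_u^-=(\Delta^-_u,B_u)$.

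\begin{lemma}\label{asym}
Let $D$ act on $V_u$ as a scalar $\delta_u$, and let $\delta_u/\delta_{u'}\to\infty$ for all $u>u'$. For positive $v$, the eigenvalues of $W_v(AD,B)$ split into groups labelled by $u$, and the $u$-th group divided by $\delta_u^{v_1}$ tends to $\spec W_v(x_u^+)$.
\end{lemma}

\begin{proof}
We may assume that $v_1>0$. Up to conjugation, $W_v(AD,B)$ is a product of $v_1$ factors $MD$ with $M=AB^l$. Let $j=\dim V_{>u}+i$ with $0\leq i\leq\dim V_u$, and put $\epsilon_j:=\delta_u^i\det D|_{V_{>u}}$. Then $\epsilon_j^{-1}\wedge^jD$ tends to the projector onto $\wedge^{\rm top}V_{>u}\otimes\wedge^iV_u$.

By Sylvester's determinant identity, the compression of $\wedge^jM$ to this space is $\wedge^i(\Delta_u^+B_u^l)$ times the determinant of the $V_{>u}$ block of $M$. This determinant is non-zero. Consequently
\[
\epsilon_j^{-v_1}\tr\wedge^jW_v(AD,B)\longrightarrow C_u\tr\wedge^iW_v(x_u^+),
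\]
where $C_u\neq0$ does not depend on $i$. So the characteristic polynomial, rescaled by $\delta_u^{v_1}$ and normalized, tends to that of $W_v(x_u^+)$ times a power of the variable.
\end{proof}

\section{Classification of the invariant subvarieties}

An irreducible closed subvariety $Y\subset X$ will be called \emph{twist invariant} if every $T_v$ has a non-zero power that preserves $Y$. Fix such a $Y$, and a countable algebraically closed field $\bk\subset\bC$ over which $t$ and $Y$ are defined. A point of $Y$ is \emph{generic} if it lies on no proper subvariety of $Y$ defined over $\bk$. Let $x=(A,B)$ be a generic point.

\subsection{The spectrum at a generic point}

\begin{proposition}\label{struct}
The dimension of $Y$ is an even number $2d$. The matrix $B$ is diagonalizable, and $\spec B$ is the union of the active strings $\sigma_i$. Their lengths $m_i$ and centres $z_i$ satisfy
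\begin{equation}\label{cent}
z_i=\zeta_is^{u_i},\qquad \sum_im_iu_i=0 .
\end{equation}
Here the $\zeta_i$ are roots of unity, the $u_i\in\bZ^d$ span $\bR^d$, and the coordinates of $s\in\bS:=(\bC^*)^d$ are algebraically independent over $\bk$.

Let $V_u$ be the sum of the eigenspaces belonging to the strings with $u_i=u$. For $r\in\bS$, let $r^{\bf u}$ act on $V_u$ as $r^u$. Then $x(r):=(Ar^{\bf u},B)$ lies in $Y$.
\end{proposition}

\begin{proof}
Let $\Lambda\subset\bC^*$ be the group generated by $t$ and $\spec B$, and let its rank be $\rho+1$. Let $d_B$ be the transcendence degree of $\spec B$ over $\bk$. Then $d_B\leq\rho$.

Write $B=B_{\rm s}B_{\rm u}$ for the Jordan decomposition. To $(\phi,\varepsilon)\in\mathrm{Hom}(\Lambda,\bC)\oplus\bC$ associate
\[
f:=\phi(B_{\rm s})+\varepsilon\log B_{\rm u}.
\]
These matrices form the Lie algebra of the Zariski closure of the group generated by any non-zero power of $B$. Hence the curves $(Ae^{\tau f},B)$ lie in $Y$. Let $\mathfrak s$ be the space of those $(\phi,\varepsilon)$ for which the curve is constant in $X$. The curves fill an orbit of dimension $\rho+2-\dim\mathfrak s$.

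For an element of $\mathfrak s$ there is a matrix $H$ with
\[
HB=BH,\qquad HA=A(H+f).
\]
Then $[H,pq]=pqf$. After adding a scalar to $H$, we have $Hp=0$ and $q(H+f)=0$. Consider the filtrations
\[
V_{(k)}=\sum_{j\leq k}A^j\bC[B]p,\qquad V^{(l)}=\bigcap_{j<l}\ker\bigl(q\,\bC[B]A^j\bigr),\qquad k,l\geq0 .
\]
Both are invariant under $B$ and $H$. By irreducibility, the first ends with $V$ and the second with $0$.

The layers of the first filtration are cyclic $\bC[B]$-modules. The matrix $A$ maps each of them onto the next, and these maps obey $AB=tBA$. They therefore obey $Af=(f+\phi(t))A$. Induction, and the same argument for rows, give
\[
\begin{aligned}
H&=kf+\tfrac12k(k+1)\phi(t)&&\hbox{on }V_{(k)}/V_{(k-1)},\\
H&=-(l+1)f+\tfrac12l(l+1)\phi(t)&&\hbox{on }V^{(l)}/V^{(l+1)}.
\end{aligned}
\]
On the piece $(k,l)$ of the associated bigraded space both formulas hold, so that
\begin{equation}\label{bigr}
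f=\tfrac12(l-k)\phi(t),\qquad H=\tfrac12k(l+1)\phi(t).
\end{equation}
If $\phi(t)=\varepsilon=0$, this forces $\phi=0$. Thus $(\phi,\varepsilon)\mapsto(\phi(t),\varepsilon)$ embeds $\mathfrak s$ into $\bC^2$.

The fibre of $\spec B$ on $Y$ through $x$ has dimension $\dim Y-d_B$. Hence
\[
\dim Y-d_B\geq\rho+2-\dim\mathfrak s\geq\rho\geq d_B .
\]
In the same way $\dim Y\geq2d_A$, while $\dim Y\leq d_A+d_B$ by Lemma \ref{trace}(a). All these inequalities are therefore equalities. So $\rho=d_B=:d$ and $\dim Y=2d$, and $\mathfrak s$ contains an element with $\phi(t)=\varepsilon=1$.

For this element, \eqref{bigr} shows that $B$ is diagonalizable on the piece $(k,l)$, and that its eigenvalues $b$ there obey $\phi(b)=(l-k)/2$. The piece is a subquotient of a cyclic module, so each $b$ occurs in it at most once. For fixed $l-k$, the number $k(l+1)$ increases strictly with $k$. Hence $H$ has simple spectrum on each generalized eigenspace of $B$. Since $B$ commutes with $H$, it is diagonalizable.

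By Lemma \ref{str}(b), $\phi$ sums to zero over each active string, that is, $\phi(z_i^2)=0$. As $\phi(t)=1$, linked active strings have the same centre, and Lemma \ref{str}(c) applies. The $z_i$ generate a group of rank $d$ and have transcendence degree $d$. Take for the coordinates of $s$ a basis of a free complement to the torsion of this group. This gives \eqref{cent}, where the second relation expresses $\det B=1$.

Finally, for sufficiently divisible $l$, Lemma \ref{str} gives $x(s^l)=T^lx\in Y$. These powers of $s$ are Zariski dense in $\bS$.
\end{proof}

From now on let $d>0$. We call the $u_i$ the \emph{weights}. Strings of different weights are not linked. Equip $\bR^d$ with the scalar product for which
\begin{equation}\label{frame}
\sum_im_i\langle u_i,w\rangle u_i=w\qquad\hbox{for all }w\in\bR^d .
\end{equation}
It depends only on the weights and on the numbers $\dim V_u$. Order the weights by a generic linear form. This defines the points $x_u^\pm$.

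\begin{lemma}\label{same}
For positive $v$, the closure of the set of spectra of $W_v$ on $Y$ is
\begin{equation}
\Bigl\{\,\bigcup_ur^u\spec W_v(x_u^+)\ \Big|\ r\in\bS\Bigr\}.
\end{equation}
In particular, the weights of $W_v$ can be identified linearly with those of $B$, with the same $\dim V_u$. Furthermore, there are $r_\pm\in\bS$ such that all the points $(r_\pm^{-u}\Delta_u^\pm,s^{-u}B_u)$ are defined over $\bk$.
\end{lemma}

\begin{proof}
The case $v_1=0$ is clear. Let $v_1>0$. By Proposition \ref{struct} applied to $W_v$, the ordered spectra of $W_v$ on $Y$ lie in finitely many cosets of $d$-dimensional subtori of $(\bC^*)^n$. These cosets are defined over $\bk$ and are permuted transitively by the symmetric group. The spectra of $Y$ are dense in the image of each of them.

Let $\lambda\in\bZ^d$ be such that $u\mapsto\lambda\cdot u$ induces the chosen order. Let $a\in(\bC^*)^n$ list the elements of the sets $\spec W_v(x^+_u)$. By Lemma \ref{asym}, at $x(e^{\tau\lambda})$ the spectrum can be ordered as $e^{v_1\tau\lambda\cdot{\bf u}}(a+o(1))$ when $\tau\to+\infty$.

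One of the cosets contains these points for arbitrarily large $\tau$. A character that is constant on this coset must be trivial on $e^{\tau\lambda\cdot{\bf u}}$ and take its constant value at $a$. So the coset contains $a$ and is invariant under this one-parameter group. The admissible $\lambda$ do not lie in finitely many proper subspaces. Hence one of the cosets equals $\{r^{\bf u}a\}$.

For $v=(1,0)$, choose a $\bk$-point of this coset and write it as $r_+^{-{\bf u}}a$. Both matrices $r_+^{-u}\Delta_u^+$ and $s^{-u}B_u$ then have their spectra in $\bk$. By Lemma \ref{trace}(a), the point is defined over $\bk$. The opposite order gives $r_-$.
\end{proof}

\subsection{The constraint on the phase shifts}

For strings of different weights, put $\xi=z_i/z_j$ and define
\begin{equation}\label{Phi}
\Phi_{ij}:=\frac{(1-t^{(m_i-m_j)/2}\xi)(1-t^{(m_j-m_i)/2}\xi)}{(1-t^{(m_i+m_j)/2}\xi)(1-t^{-(m_i+m_j)/2}\xi)},\qquad
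D_i:=\frac{\prod_{u_j>u_i}\Phi_{ij}}{\prod_{u_j<u_i}\Phi_{ij}} .
\end{equation}
The factor $\Phi_{ij}$ is the product over $\sigma_i$ of the function $h$ of Lemma \ref{schur}, when $\chi$ has the roots $\sigma_j$. We regard the total phase shifts $D_i\in\bk(s)$ as rational functions on $\bS$.

\begin{lemma}\label{shift}
For every prime divisor of $\bS$ there is a linear form $\ell$ on $\bR^d$ such that the orders along this divisor satisfy $\ord D_i=m_i\ell(u_i)$ for all $i$.
\end{lemma}

\begin{proof}
By Lemma \ref{schur}, $D_i$ is the ratio of the coordinates of $\sigma_i$ at $x^+_{u_i}$ and at $x^-_{u_i}$. By Lemma \ref{same}, these coordinates lie in $\bk^*r_\pm^{m_iu_i}s^{u_i}$. Hence $\prod_iD_i^{e_i}\in\bk^*$ for all integers $e_i$ with $\sum_ie_im_iu_i=0$. So the numbers $\ord D_i$ satisfy every linear relation that the vectors $m_iu_i$ satisfy.
\end{proof}

Let $\gamma\in\bZ^d$ be primitive and parallel to the difference of two distinct weights. We choose its sign so that it is positive for our order. Call a weight or a string \emph{upper}, \emph{middle} or \emph{lower} according as $\langle u,\gamma\rangle$ is positive, zero or negative.

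For a root of unity $\eta$, we say that the strings $i$ and $j$ \emph{meet at} $\eta$ if $z_i=z_j$ on the hypersurface $s^\gamma=\eta$. This means that
\begin{equation}
u_i-u_j=h_{ij}\gamma\quad\hbox{with }h_{ij}\in\bZ,\qquad \zeta_i\eta^{h_{ij}}=\zeta_j .
\end{equation}
It is an equivalence relation. We call $\eta$ a \emph{collision} if two strings of different weights meet at $\eta$. The set of collisions is finite and non-empty.

\begin{proposition}\label{line}
{\rm (a)} The number $m_i|\langle u_i,\gamma\rangle|$ is the same for all upper and lower strings.

{\rm (b)} At a collision, every equivalence class either consists of middle strings, or contains exactly one upper and one lower string.

{\rm (c)} Let $L$ be a line parallel to $\gamma$ that contains an upper or a lower weight. Then $L$ contains exactly one upper and one lower weight. For some $k$, the strings of each of these two weights form a single $\bZ_k$-orbit. If $L$ contains a middle weight, then the set of its strings is invariant under $\bZ_k$.
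\end{proposition}

\begin{proof}
Fix a collision $\eta$ and consider the prime divisors $s^\gamma=\eta t^\kappa$, $\kappa\in\bQ$. By \eqref{irr}, $\Phi_{ij}$ can have a zero or a pole on such a divisor only if $i$ and $j$ meet at $\eta$. In that case its poles are at $h_{ij}\kappa=\pm(m_i+m_j)/2$, and its zeros are at $h_{ij}\kappa=\pm(m_i-m_j)/2$.

Let $\kappa$ be the maximum of $(m_i+m_j)/(2|h_{ij}|)$ over the pairs of different weights that meet at $\eta$. Call the pairs attaining the maximum \emph{tight}. On the divisor $s^\gamma=\eta t^\kappa$, the function $\Phi_{ij}$ has a simple pole if the pair is tight, and has order zero otherwise. Lemma \ref{shift} gives
\begin{equation}\label{tight}
m_i\ell(u_i)=\#\{j\hbox{ tight with }i,\ u_j<u_i\}-\#\{j\hbox{ tight with }i,\ u_j>u_i\}.
\end{equation}
Multiply by $u_i$ and sum over $i$. The right-hand side becomes the sum of the vectors $|h_{ij}|\gamma$ over the tight pairs. By \eqref{frame}, $\ell$ is thus a positive multiple of $\langle\,\cdot\,,\gamma\rangle$.

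Within one equivalence class write $u_i=u_*+h_i\gamma$, and attach to the string $i$ the interval
\[
I_i=[\kappa h_i-m_i/2,\ \kappa h_i+m_i/2].
\]
Intervals of different weights have disjoint interiors, and they touch precisely for the tight pairs. Strings of equal weight in the class have the same centre, so their intervals are concentric and of different lengths. It follows that each string has at most one tight partner below it and at most one above it.

By \eqref{tight}, an upper string has a partner below and none above, a lower string has a partner above and none below, and a middle string has both or neither. Moreover $m_i|\ell(u_i)|=1$ for all upper and lower strings. This proves (a).

Suppose that a class contains two upper strings $i$ and $i'$. If their weights were equal, they would coincide by (a). So let $h_i>h_{i'}$, and let $j$ be the partner below $i$. Since $I_j$ touches $I_i$, it cannot lie below $I_{i'}$. Thus $h_j\geq h_{i'}$, and $j$ is an upper string with a partner above, which is impossible. The same argument applies to lower strings. A chain of tight partners that starts at an upper string ends at a lower one, and conversely. This proves (b).

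By (b), $L$ carries both upper and lower strings. An upper string $i$ and a lower string $j$ on $L$ meet at exactly $h_{ij}$ roots of unity. Hence, for each upper $i$ on $L$, the number of collisions equals $\sum_jh_{ij}$, summed over the lower strings on $L$. This sum increases strictly with the weight of $i$. So there is only one upper weight on $L$, and similarly only one lower weight. Let $h\gamma$ be their difference. By (a), the strings of each of the two weights have a common length.

Let $Z^+$ and $Z^-$ be the sets of the $\zeta_i$ of the upper and of the lower strings on $L$. By (b), $\eta^hZ^+=Z^-$ for every collision $\eta$. Every element of $Z^+$ is carried to a given element of $Z^-$ by some such $\eta^h$. Therefore the stabilizer of $Z^+$ in $\bC^*$ is transitive on $Z^+$. So $Z^+$ and $Z^-$ are cosets of the same group $\bZ_k$.

Finally, let $i$ and $i'$ be upper strings on $L$, of length $m$. By Lemma \ref{shift}, $D_i$ and $D_{i'}$ have the same divisor. Fix a collision $\eta$ and compare their orders along $s^\gamma=\eta t^\kappa$ for all $\kappa$. The lower partners contribute equally. By \eqref{Phi}, the contribution of the middle strings $j$ that meet $i$ is encoded by the Laurent polynomial
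\[
(Q^m-Q^{-m})\sum_j(Q^{m_j}-Q^{-m_j}).
\]
Hence the middle strings that meet $i$ at $\eta$ have the same lengths as those that meet $i'$. Every middle string on $L$ meets $i$ at some collision. It follows that the set of middle strings on $L$ is invariant under $\zeta_{i'}/\zeta_i$.
\end{proof}

\subsection{Identification of the symmetry group}

Let $F$ be the group of the elements of $(\bC^*)^2$ that fix $Y$ pointwise. It is contained in $\bZ_n\times\bZ_n$.

\begin{proposition}\label{wts}
The non-zero weights are the vertices of a cross-polytope centred at $0$, or else $d\geq2$ and the weights are the vertices of a regular simplex. For every positive $v$ there is an integer $k_v$ with the following properties. The set of strings of $W_v$ is invariant under $\bZ_{k_v}$, the strings of each non-zero weight form one orbit, and $\{g^v\mid g\in F\}=\bZ_{k_v}$. For each weight $u\neq0$, the group $F$ fixes $x_u^+$, and $|F|=\dim V_u$.
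\end{proposition}

\begin{proof}
Let $u_0$ be a weight of maximal norm. For any other weight $u$ we have $\langle u_0,u_0-u\rangle>0$, so Proposition \ref{line}(c) applies to the line through $u_0$ and $u$. This line carries two outer weights, one of which is $u_0$, and possibly a middle weight. Let $\Omega$ be the set of the outer weights of all these lines.

By Lemma \ref{same}, the set $\Omega$ is the same for all positive $v$. Let $k_v$ be the number of strings of $W_v$ of weight $u_0$. By Proposition \ref{line}(c), the set of all strings of $W_v$ is invariant under $\bZ_{k_v}$. For $u\in\Omega$, the spectrum of $W_v(x_u^+)$ is the union of one $\bZ_{k_v}$-orbit of strings. By \eqref{irr}, its stabilizer in $\bC^*$ is exactly $\bZ_{k_v}$. Applying Lemma \ref{trace}(b) to $x$ and to $x_u^+$, we obtain
\begin{equation}\label{F}
F=\{g\mid g^v\in\bZ_{k_v}\hbox{ for all positive }v\}=\mathrm{Stab}(x_u^+),\qquad u\in\Omega .
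\end{equation}

By Lemma \ref{str}, the element $(\zeta,1)$ fixes $x^+_u$ if and only if $\zeta^m=1$, where $m$ is the length of the strings of $B$ of weight $u$. By \eqref{F}, $m$ does not depend on $u\in\Omega$. Hence neither does $\nu:=\dim V_u$. The same reasoning, with $W_v$ in the role of $B$, shows that the kernel of $g\mapsto g^v$ on $F$ has order $\nu/k_v$.

The image of this map thus has order $k_v/K$, where $K:=\nu/|F|$. The image lies in $\bZ_{k_v}$, so $K$ is an integer. By \eqref{F}, every $g$ with $g^K\in F$ belongs to $F$. There are $K^2|F|$ such elements, whence $K=1$.

It remains to describe the weights. By Proposition \ref{line}(a), the two outer weights on a line through $u_0$ have equal norms, and a middle weight is their midpoint. So $\Omega$ is the set of all weights of maximal norm. As $u_0\in\Omega$ was arbitrary, any other weight is a centre of symmetry of $\Omega$. By \eqref{cent} it is then zero.

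Let $u,u',u''\in\Omega$ be distinct, with $|u''-u|<|u''-u'|$. Then $\langle u'',u-u'\rangle>0$. Proposition \ref{line}(a) for the direction $u-u'$ gives $\langle u'',u-u'\rangle=\langle u,u-u'\rangle$. Thus the triangle has a right angle at $u$. The other outer weight on the parallel line through $u''$ is $u''+u'-u$, and it belongs to $\Omega$. By Lemma \ref{geom}, $\Omega$ is the vertex set of a regular simplex or of a cross-polytope. Its centre is $0$ by \eqref{cent}. A simplex with $d\geq2$ has no centre of symmetry, so $0$ is not a weight in that case.
\end{proof}

We can now prove the main algebraic result.

\begin{theorem}\label{alg}
Let $t\in\bC^*$ not be a root of unity. The twist invariant subvarieties of $X$ of positive dimension are precisely the connected components of positive dimension of the fixed sets $X^G$, where $G$ is a subgroup of $\cG$.
\end{theorem}

\begin{proof}
The components of the $X^G$ are smooth and finite in number, and $\Gamma$ permutes them. Hence they are twist invariant. Conversely, let $Y$ be twist invariant with $d>0$. In the simplex case we put $G:=F$.

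In the cross-polytope case we need a reflection as well. Fix a positive $v$ and write $k=k_v$. For a weight $u\neq0$, let $w_u$ be the common $k$-th power of the centres of the strings of $W_v$ of weight $u$. As a function of $s$, the product $w_uw_{-u}$ is constant.

This constant does not depend on $u$. Indeed, let $u'$ be a non-zero weight orthogonal to $u$, and take a collision in the direction $u-u'$. By Proposition \ref{line}(b), we have $w_u=w_{u'}$ and $w_{-u}=w_{-u'}$ on the corresponding hypersurface. Denote the constant by $\omega_v$.

Now consider a string of weight zero with centre $z$. In the direction $u$, it meets a string of weight $u$ at some collision. It then meets a string of weight $-u$ too, so $z^{2k}=\omega_v$. Consequently the reflections
\begin{equation}\label{refl}
b\mapsto\omega/b,\qquad \omega^k=\omega_v,
\end{equation}
permute the strings of $W_v$ and reverse their weights. Each string of weight zero is preserved by one of these reflections.

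Fix a weight $u\neq0$. The points $\iota(x_u^+)$ and $x^+_{-u}$ of $X_{|F|}$ are both fixed by $F$. By Lemma \ref{ind}, $x_{-u}^+=g\iota(x_u^+)$ for some $g\in(\bC^*)^2$. Comparing spectra and using Lemma \ref{same}, we find that $(g^v)^{k_v}=\omega_v$ for every positive $v$. So $g\iota$ preserves the spectra of all these $W_v$ at $x$. By Lemma \ref{trace}(b) it fixes $x$, and then $g\in\bZ_n\times\bZ_n$ because $\det A=\det B=1$. As $x$ is generic, $g\iota$ fixes $Y$ pointwise. We let $G\subset\cG$ be generated by $F$ and $g\iota$.

In both cases, let $Z$ be the component of $X^G$ that contains $Y$. By Lemma \ref{trace}(b), the Hamiltonian vector fields of the functions $\tr W_v^j$ span every tangent space of $X$. Those of their $G$-averages therefore span every tangent space of $Z$. Such an average has the form $\tr\varphi(W_v)$. Here the Laurent polynomial $\varphi$ is invariant under $\bZ_{k_v}$ and, in the cross-polytope case, under \eqref{refl}.

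We claim that the flow of $\tr\varphi(W_v)$ through $x$ stays in $Y$. To simplify the notation, let $W_v=B$. The function $f$ in \eqref{flow} is invariant under $\bZ_k$ and, in the cross-polytope case, odd under \eqref{refl}. Let $\theta_i$ be its mean value over $\sigma_i$. By Proposition \ref{wts}, $\theta_i$ depends only on $u_i$ if $u_i\neq0$.

In the simplex case, the only linear relation between the weights is $\sum m_iu_i=0$, and $\sum m_i\theta_i=\tr f(B)=0$. In the cross-polytope case, opposite weights have opposite $\theta_i$, and $\theta_i=0$ if $u_i=0$. In both cases $\theta_i=\lambda\cdot u_i$ for some $\lambda\in\bC^d$. By Lemma \ref{str}, the flow is
\begin{equation}\label{torus}
\tau\mapsto x(e^{\tau\lambda})\in Y .
\end{equation}
Thus $T_xZ\subset T_xY$. Since $x$ is a smooth point of $Y$ and $Z$ is irreducible, $Y=Z$.
\end{proof}

\subsection{Finiteness of the exceptional set}

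Let $\cE\subset X$ be the set of the points that are fixed by a non-zero power of every Dehn twist. It is $\Gamma$-invariant and contains all finite orbits. We use Laurent's theorem \cite{La} in the following form. If an irreducible subvariety of a complex torus has a Zariski dense set of points whose coordinates lie in a fixed subgroup of $\bC^*$ of finite rank, then it is a coset of a subtorus.

\begin{theorem}\label{fin}
The set $\cE$ is finite. In particular, $\Gamma$ has only finitely many finite orbits on $X$.
\end{theorem}

\begin{proof}
Otherwise the Zariski closure of $\cE$ has a component $Y$ of positive dimension. This component is twist invariant, and we use the previous notation for it. By Proposition \ref{struct} with $d=0$, at the points of $\cE$ all eigenvalues of all $W_v$ lie in the divisible hull of $t^\bZ$.

Fix $l$, and consider the closure in $(\bC^*)^{3n}$ of the set of ordered spectra of $(A,B,AB^l)$ on $Y$. By Laurent's theorem its components are cosets of subtori, passing through points with coordinates in that hull. By Lemma \ref{trace}(a), they project with finite fibres to the first $2n$ coordinates. Hence, at the generic point $x$, every eigenvalue of $AB^l$ lies in the divisible hull $\Lambda'$ of the group generated by $t$, $\spec A$ and $\spec B$. The group $\Lambda'$ has finite rank and does not depend on $l$.

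The hypersurface
\[
\{(r,a)\in\bS\times\bC^*\mid\det(a-Ar^{\bf u})=0\}
\]
is finite over $\bS$. For sufficiently divisible $l$ we have $x(s^l)=T^lx$, so its points over $r=s^l$ have coordinates in $\Lambda'$. These points are Zariski dense in it. By Laurent's theorem again, its components are cosets of subtori.

Let $\lambda$ induce our order on the weights. It follows that each eigenvalue of $Ae^{\tau\lambda\cdot{\bf u}}$ has the exact form $Ce^{\kappa\tau}$ for $\tau\in\bR$, with constants $C$ and $\kappa$. Letting $\tau\to\pm\infty$ in Lemma \ref{asym}, we get $\spec\Delta_u^+=\spec\Delta_u^-$ for every weight $u$. Taking determinants and using Lemma \ref{schur} gives
\[
\prod_{u_i=u}D_i=1 .
\]
But if $u$ is an upper weight for some $\gamma$, then by \eqref{tight} this product has positive order along a divisor. This is a contradiction.
\end{proof}

\section{On the modular dynamics of the compact systems}

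We return to $t=e^{2\ri y}$ with $y/\pi$ irrational. Irreducible unitary pairs that are conjugate are unitarily conjugate, so $P$ is embedded in $X$. It is a semialgebraic submanifold of the real locus of the involution $(A,B)\mapsto((A^\dagger)^{-1},(B^\dagger)^{-1})$, and $T_xX=T_xP\otimes\bC$. Therefore each symmetric submanifold is a component of $Y\cap P$ for a component $Y$ of some $X^G$, and it is Zariski dense in $Y$.

In this section $\Gamma'$ is any subgroup of $\Gamma$ that contains a non-zero power of every Dehn twist.

\begin{lemma}\label{liou}
Let $Q$ be a symmetric submanifold of positive dimension, with Zariski closure $Y$. Let $\mu$ be a finite Borel measure on $Q$ that vanishes on the proper subvarieties of $Y$ and is invariant under a non-zero power of every Dehn twist. Then $\mu$ is a multiple of the Liouville measure of $Q$.
\end{lemma}

\begin{proof}
Since $\bk$ is countable, $\mu$-almost every point is generic in $Y$. Consider the averaged functions $\tr\varphi(W_v)$ from the proof of Theorem \ref{alg}. On $P$, their real and imaginary parts are functions of the same kind. The Hamiltonian vector fields of these real functions span the tangent space of $Q$ at every point. We show that their flows preserve $\mu$, again writing $W_v=B$.

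Let $T^l$ preserve $\mu$, and let $x\in Q$ be generic. Let $K$ be the compact closure of the group generated by $B^l$. The coordinates of $s$ and the number $t$ are multiplicatively independent and have modulus one. By Kronecker's theorem, $K$ contains all $r^{\bf u}$ with $|r_1|=\dots=|r_d|=1$.

By \eqref{torus} and Lemma \ref{str}, the flow at time $\tau$ acts on the points $(Ah,B)$, $h\in K$, as the translation of $h$ by one such $r^{\bf u}$. For a continuous function $\psi$ on $Q$, the averages of $\psi$ along the $T^l$-orbit of $x$ converge to $\int_K\psi(Ah,B)\,dh$. This limit does not change when $\psi$ is composed with the flow. Integrating over $x$ shows that the flow preserves $\mu$.

The flows also preserve the Liouville measure. So the density of $\mu$, viewed as a distribution, is annihilated by vector fields that span $TQ$. As $Q$ is connected, the density is constant.
\end{proof}

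\begin{theorem}\label{meas}
The ergodic $\Gamma'$-invariant probability measures on $P$ are the uniform measures on the finite orbits and the normalized Liouville measures on the sets $\Gamma'Q$, where $Q$ is a symmetric submanifold of positive dimension. There are only finitely many of them.
\end{theorem}

\begin{proof}
Let $\mu$ be ergodic, and let $Y\subset X$ be an irreducible subvariety of minimal dimension with $\mu(Y\cap P)>0$. Its distinct $\Gamma'$-translates have equal measure and intersect in null sets. So there are finitely many of them, and $Y$ is twist invariant.

If $Y$ is a point, then $\mu$ is uniform on a finite orbit. Otherwise Theorem \ref{alg} and Lemma \ref{liou} show that $\mu$ is a multiple of the Liouville measure on each component of $Y\cap P$. By ergodicity it has the stated form.

Conversely, apply Lemma \ref{liou} to the restriction of the Liouville measure of $Q$ to an invariant Borel set. This shows that the listed measures are ergodic. Their number is finite by Theorem \ref{fin}.
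\end{proof}

\begin{theorem}\label{orb}
For every $x\in P$ outside the finite set $\cE$, the closure of $\Gamma'x$ is $\Gamma'P_x$. In particular, the orbit is dense in $P$ if $x\notin\cE$ has trivial stabilizer in $\cG$.
\end{theorem}

\begin{proof}
Let $Z$ be the closure of $\Gamma'x$. Clearly $Z\subset\Gamma'P_x$. We use standard facts on Nash (analytic and semialgebraic) manifolds and maps \cite{BCR}.

Consider the Nash maps $\psi\colon M\to P$ with $M$ connected, $\psi(M)\subset Z$ and $x\in\overline{\psi(M)}$. The constant map to $x$ is one of them. Choose $\psi$ such that $e:=\dim\psi(M)$ is maximal. The Zariski closure $Y\subset X$ of $\psi(M)$ is irreducible and has complex dimension $e$.

We claim that $Y$ is twist invariant. By symmetry it is enough to consider $T$. Up to a nowhere dense set, $M$ is covered by finitely many connected open semialgebraic sets on which the distinct eigenvalues of $B$ are Nash functions. Choose one of them, $M'$, with $x\in\overline{\psi(M')}$. The eigenvalues define a map from $M'$ to a compact torus. Let $K$ be the closed subgroup generated by its image, and let $K^0$ be the identity component of $K$.

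Outside countably many proper analytic subsets of $M'$, the tuple of eigenvalues generates a dense subgroup of $K$. At such a point, the closure of the orbit of any non-zero power of $T$ contains all $(Ah,B)$ with $h\in K^0$, where $h$ acts by scalars on the eigenspaces of $B$. Since $Z$ is closed, $(Ah,B)$ defines a Nash map from $K^0\times M'$ into $Z$.

The image of this map contains $\psi(M')$, which is Zariski dense in $Y$. By the maximality of $e$, the Zariski closure of the image is $Y$. If $l$ is divisible by the order of $K/K^0$, then $T^l\psi(M')$ lies in this image. Hence $T^lY=Y$, which proves the claim.

We have $x\in Y$ and $x\notin\cE$, so $e>0$. By Theorem \ref{alg}, the component $Q$ of $Y\cap P$ through $x$ is a symmetric submanifold of dimension $e$. It contains $P_x$ and the connected set $\psi(M)$. Since $\psi(M)\subset\Gamma'P_x$, we have $e\leq\dim P_x$. Thus $Q=P_x$.

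The closed set $Z\cap Q$ contains $\psi(M)$, so it has positive Liouville measure in $Q$. It is invariant under a non-zero power of every Dehn twist. By Lemma \ref{liou} it has full measure, and therefore it equals $Q$.
\end{proof}

\begin{remark}
Proposition \ref{wts} describes the particle configurations on an invariant subvariety of dimension $2d$. There are either $d+1$ identical groups of particles with fixed centre of mass, or $d$ groups together with their mirror images and possibly some particles at rest. These are the configurations of many-body systems of types $A_d$ and $BC_d$.

If $n$ is prime, then $F$ is trivial, since its order is a power of $n$ and is at most $n/2$. In this case the twist invariant subvarieties with $0<d<n-1$ are components of the fixed sets of the $n^2$ involutions $g\iota$.
\end{remark}

\section{Conclusion}

For irrational $y/\pi$ we have classified the infinite orbit closures and the non-atomic invariant probability measures of the modular group on the compact RS phase spaces. They are all accounted for by the finite group $\cG$. The argument never assumes that $A$ or $B$ has simple spectrum, and this is why it treats the type (i) and type (ii) systems together. Theorems \ref{alg} and \ref{fin} hold for complex couplings as well.

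Three questions are left open. First, we proved that $\cE$ is finite but did not list its points. The isolated fixed points of subgroups of $\cG$ belong to it, and we do not claim that they exhaust it. Second, the rational couplings admitted in \cite{FKl} are not covered. Condition \eqref{irr} is used in an essential way, both to make the strings concentric and to separate the poles of the phase shifts. Third, it is natural to ask whether every stationary measure of a random walk on $\Gamma$ is invariant, as proved for $n=2$ in \cite{CDM} for the walks considered there. Together with Theorem \ref{meas}, this would determine the possible limit distributions of random orbits.

\appendix

\section{Some properties of the trace functions}

Here we prove Lemma \ref{trace}. Let $\mathcal N$ be the cone of all pairs of $\nu\times\nu$ matrices, invertible or not, for which $R:=AB-tBA$ has rank at most one. Write $R=pq$. The ring $\mathcal O$ of conjugation invariant polynomials on $\mathcal N$ is generated by the traces of words in $A$ and $B$, and it separates the irreducible pairs \cite{Pr}.

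\medskip\noindent{\it Proof of (a).}
We use the argument of Laffey's triangularization theorem \cite{Laf}. If $q$ annihilates $\ker B$, then $\ker B$ is invariant under $A$. Otherwise $p$ lies in the image of $B$, and this image is invariant under $A$. By induction on $\nu$, it follows that two nilpotent matrices forming a point of $\mathcal N$ are simultaneously strictly triangular. Thus the coefficients of the characteristic polynomials of $A$ and $B$ cut out the null cone of $\mathcal N$. By Hilbert's criterion, $\mathcal O$ is a finite module over the ring that they generate. \qed

\medskip\noindent{\it Proof of (b).}
It suffices to show that the $\tr W_v^j$ with positive $v$ generate $\mathcal O$. Indeed, on $X$ the matrices $A^{-1}$ and $B^{-1}$ are polynomials in $A$ and $B$ with coefficients in $\mathcal O$.

The ring $\mathcal O$ is graded by the degrees $(a,b)$ in $A$ and $B$. The case $ab=0$ is trivial, so let $a,b\geq1$. We write $\equiv$ for equality modulo products of elements of positive degree. For a word $U$, let $e(U)$ be the number of pairs of letters in $U$ in which an $A$ precedes a $B$.

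Since $\tr(RU_1RU_2)=\tr(RU_1)\tr(RU_2)\equiv0$, every word $U$ of degree $(a-1,b-1)$ satisfies
\begin{equation}
\tr(RU)\equiv t^{e(U)}\Theta,\qquad \Theta:=\tr(RB^{b-1}A^{a-1}).
\end{equation}
Now let $U$ have degree $(a-1,b)$, and let its $i$-th letter $B$ be preceded by $x_i$ letters $A$. Write $U=U_i'BU_i''$ by splitting at this letter. Moving $A$ through $U$ gives
\[
AU=t^bUA+\sum_{i=1}^bt^{i-1}U_i'RU_i''.
\]
A count of pairs shows that $i-1+e(U_i''U_i')=e(U)+a(i-1)-bx_i$. Taking traces, we obtain
\begin{equation}\label{chr}
(1-t^b)\tr(UA)\equiv t^{e(U)}\sum_{i=1}^bt^{a(i-1)-bx_i}\,\Theta .
\end{equation}
So the trace of every word of degree $(a,b)$ is equivalent to a multiple of $\Theta$.

Choose $x_i=\lfloor a(i-1)/b\rfloor$ and put $j=\gcd(a,b)$. Then $UA$ is the $j$-th power of the Christoffel word representing $W_v$, where $v=(a,b)/j$ \cite{OZ}. The exponents in the sum in \eqref{chr} run $j$ times through $0,j,\dots,b-j$. Therefore
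\[
\tr W_v^j\equiv\frac{j\,t^{e(U)}}{1-t^j}\,\Theta .
\]
The coefficient is non-zero, and induction on $a+b$ completes the proof. \qed

\section{Two elementary lemmas}

\begin{applemma}\label{geom}
Let $\Omega$ be a finite set of at least two points in a Euclidean space. Suppose that for distinct $u,u',u''\in\Omega$ with $|u''-u|<|u''-u'|$, the triangle has a right angle at $u$ and $u'+u''-u\in\Omega$. Then $\Omega$ is the vertex set of a regular simplex or of a cross-polytope.
\end{applemma}

\begin{proof}
A triangle in $\Omega$ that is not equilateral has a right angle. Its legs are equal, since otherwise it would have a second right angle. Let $\delta$ be the diameter of $\Omega$, and call a pair of points at distance $\delta$ diametral. Any third point is equidistant from the two points of a diametral pair, at distance $\delta$ or $\delta/\sqrt2$.

If the second value never occurs, then all distances equal $\delta$, and $\Omega$ is a regular simplex. Otherwise $\Omega$ contains a square with diametral diagonals $uu'$ and $ww'$. Let $o$ be its centre.

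For any further point $z$, the vector $z-o$ is orthogonal to the square. Thus $|z-u|=|z-w|\geq\delta/\sqrt2=|u-w|$, and the triangle $zuw$ must be equilateral. Hence $|z-u|=\delta/\sqrt2$, and so $|z-o|=\delta/2$ and $2o-z\in\Omega$. Therefore $\Omega$ consists of diametral pairs centred at $o$. Any two of them are orthogonal, by the equidistance noted above.
\end{proof}

\begin{applemma}\label{ind}
Let $F\subset(\bC^*)^2$ be a subgroup of order $\nu$. Any two points of $X_\nu$ fixed by $F$ lie on the same orbit of $(\bC^*)^2$.
\end{applemma}

\begin{proof}
View a fixed point as an irreducible representation of the free group on $A$ and $B$. The commutator $C=ABA^{-1}B^{-1}$ has the simple eigenvalue $t^{1-\nu}$, and its other eigenvalues equal $t$. Let $L$ be the eigenline of the simple eigenvalue.

For $g\in F$, there is a matrix that conjugates $(A,B)$ to $(g_1A,g_2B)$. It is unique up to a scalar and commutes with $C$. Normalize it to be the identity on $L$. These matrices then form a representation of $F$.

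A word $U$ of degree $v\in\bZ^2$ maps $L$ into the weight space of the character $g\mapsto g^v$. All $\nu$ characters of $F$ arise in this way, so every weight space is a line. Let $\Pi$ be the group of the words for which the character is trivial. Our representation is induced from the character $\psi$ by which $\Pi$ acts on $L$.

The value $\psi(U^{-1}CU)$ is the eigenvalue of $C$ on $UL$. It equals $t^{1-\nu}$ if $U\in\Pi$, and $t$ otherwise. So $\psi$ is prescribed on the commutator subgroup of the free group. Two such characters $\psi$ thus differ by a character of the image of $\Pi$ in $\bZ^2$. This extends to a character of $\bZ^2$, which is the required element of $(\bC^*)^2$.
\end{proof}

\end{document}
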